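\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\title{\bf Exact quantization conditions for the elliptic\\ Ruijsenaars difference operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
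\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ep}{\epsilon}
\newcommand{\vep}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ws}{w^{\mathrm{sym}}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\maketitle
\begin{abstract}
We determine the joint spectrum of the elliptic Ruijsenaars system on a circle, for any number of particles, any coupling with $pq<t<1$, and almost every Planck constant. On a sufficiently long circle, the eigenstates are in bijection with the solutions of explicit Bethe equations. These are the Bethe--Yang equations of the hyperbolic system, corrected by the Nekrasov--Shatashvili instanton series and by its modular dual. We show that both series converge and that the equations are exact. The spectrum on a circle of any other length follows by analytic continuation. This proves, for Diophantine Planck constant, the non-perturbative quantization conditions conjectured by Hatsuda, Sciarappa and Zakany.
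\par\medskip\noindent
{\sl Keywords\/}:\ \ Ruijsenaars difference operators, Baxter equation, Nekrasov--Shatashvili limit, modular double
\par\noindent
{\sl 2020 Mathematics Subject Classification\/}:\ \ 81Q80; 33E30, 39A70, 81T60
\end{abstract}
\tableofcontents

\section{Introduction}

We study the spectrum of the commuting elliptic difference operators introduced by Ruijsenaars \cite{R1987}, which describe $n$ relativistic quantum particles on a circle. Langmann, Noumi and Shiraishi \cite{LNS} constructed joint eigenfunctions and eigenvalues as power series in the elliptic nome $p$, starting from the Macdonald polynomials. They proved convergence for small $p$, with a radius depending on the state. Small $p$ means that the circle is short compared with the range of the interaction. In this paper we solve the eigenvalue problem from the opposite end, that of a long circle, for all states at once.

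\subsection{Motivation}

We write the three parameters of the system as
\begin{equation}\label{eq:pqt}
p=e^{-2\pi a/L},\qquad q=e^{-2\pi b/L},\qquad t=e^{-2\pi g/L}\qquad(a,b,L>0,\ \ 0<g<a+b).
\end{equation}
Here $L$ is the length of the circle, $a$ is the range of the interaction, $b/a$ plays the role of the Planck constant, and $g$ is the coupling. As $L\to\infty$ one obtains the hyperbolic system, whose scattering for $g=a/2$ is that of sine-Gordon solitons \cite{R2001}. The use of the elliptic system as a finite volume version of the hyperbolic one is among the motivations given in \cite[Section 7]{LNS}. In this regime $p$, $q$ and $t$ are all close to $1$, so perturbation theory in $p$ is of no direct help.

One expects the levels on a long circle to be close to the solutions of the Bethe--Yang equations, which involve only the two-body scattering phase. For two particles this was examined by Bajnok and Roth \cite{BR}, who found that there are finite size corrections. A precise prediction comes from gauge theory. Nekrasov and Shatashvili \cite{NS} proposed that the corrections are given by a limit of the instanton partition function of the five-dimensional $U(n)$ theory with adjoint matter; the eigenvalues should be the corresponding Wilson loops \cite{BKK}. This yields power series in $e^{-2\pi L/a}$, whose coefficients have poles at rational values of $b/a$. Following the treatment of the relativistic Toda chain in \cite{HM}, Hatsuda, Sciarappa and Zakany \cite{HSZ} conjectured that the exact conditions are obtained by adding the same series with $a$ and $b$ exchanged. They tested this numerically, mostly for $n=2$.

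Our main result, Theorem \ref{thm:main}, establishes these conditions for every $n$ and $g$, provided that $b/a$ is Diophantine and $L$ is large. It includes the convergence of the series and the completeness of the solutions. Theorem \ref{thm:allL} then gives the spectrum for every $L>0$. We know of no earlier proof, even for $n=2$ and general coupling.

The proof rests on a Baxter equation for the eigenvalues of the integral operators defined by the kernel function of Ruijsenaars \cite{R2009}. These are the $Q$-operators of Rains and Rosengren \cite{RR}. We show that the Baxter equation has at most one solution near each solution of the Bethe--Yang equations. We then produce one solution from the Hilbert space and another from the instanton series, and conclude that they coincide.

Several ideas that we use are due to others. Quantization through the cancellation of poles in a Baxter function goes back to the Toda chain \cite{PG}, where it was related to the proposal of \cite{NS} by Kozlowski and Teschner \cite{KT}. Modular dual Baxter equations for the $q$-Toda chain appear in \cite{KLS,BKP}. The description of the Nekrasov--Shatashvili limit by infinitely many Bethe roots is from \cite{FMPR,NPS}, and the sums over Young diagrams in Section \ref{sec:formal} are the $q$-characters of \cite{NPS,N2016,FJMM}. For the elliptic Calogero--Moser system, Grekov and Nekrasov \cite{GN} used such sums (``folded instantons'') to solve the quantum spectral curve; Lemma \ref{lem:bilinear} is a multiplicative identity of the same kind. Finally, the recent preprint \cite{Ko} identifies the Wilson loops, as formal series, with the eigenvalues of formal eigenfunctions in an asymptotic domain. We do not use that result.

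\subsection{Notations}

\noindent(0) We fix $n\ge2$, and write $\ii=\sqrt{-1}$, $\bN=\bZ_{\ge0}$, $x_{ij}=x_i/x_j$ and $|u|=\max_j|u_j|$. The $r$th elementary symmetric function is $e_r$. The letters $C$ and $c$ denote positive constants which may change from line to line.

\smallskip\noindent(1) With $(z;p)_\infty=\prod_{k\ge0}(1-p^kz)$ and $(z;p,q)_\infty=\prod_{k,l\ge0}(1-p^kq^lz)$, we set
\[
\theta(z)=(z;p)_\infty(p/z;p)_\infty=\frac1{(p;p)_\infty}\sum_{m\in\bZ}(-1)^mp^{\binom m2}z^m,\qquad
\Gamma(z)=\frac{(pq/z;p,q)_\infty}{(z;p,q)_\infty}.
\]

\smallskip\noindent(2) In addition to \eqref{eq:pqt} we use
\[
t^*=pq/t,\qquad g^*=a+b-g,\qquad \gamma=g-b,\qquad \ell=\frac{L}{ab},\qquad \varsigma=(-1)^{n+1}.
\]

\smallskip\noindent(3) Rows and columns of Young diagrams are numbered from $0$. Thus $(k,l)\in\mu$ means $k\ge0$ and $0\le l<\mu_k$.

\smallskip\noindent(4) A real number $\omega$ is {\em Diophantine} if $|1-e^{2\pi\ii m\omega}|\ge c|m|^{-\nu}$ for some $c,\nu>0$ and all integers $m\ne0$. Almost every $\omega$ has this property, and then so does $1/\omega$.

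\section{Summary of results}\label{sec:summary}

\subsection{The Hamiltonians}

For $r=0,\ldots,n$, the elliptic Ruijsenaars operators and their normalized versions are
\begin{equation}\label{eq:H}
\cD^{(r)}=t^{\binom r2}\sum_{|J|=r}\ \prod_{i\in J,\,j\notin J}\frac{\theta(tx_{ij})}{\theta(x_{ij})}\prod_{i\in J}T_{q,x_i},
\qquad
H_r=t^{-r(n-1)/2}e^{-\pi g\gamma r(n-r)/(aL)}\,\cD^{(r)},
\end{equation}
where $J\subseteq\{1,\ldots,n\}$ and $T_{q,x_i}$ replaces $x_i$ by $qx_i$. The Hilbert space consists of symmetric functions on the torus $\bT^n$, with the scalar product
\[
\br{\varphi,\psi}=\int_{\bT^n}\overline{\varphi(x)}\psi(x)\,\ws(x)\,d\omega(x),\qquad
\ws(x)=\prod_{i\ne j}\frac{\Gamma(tx_{ij})}{\Gamma(x_{ij})},
\]
where $d\omega$ is the Haar measure. We let the operators act on the dense subspace
\[
\cC=\Pi(x)^{-1}\,\bC[x^{\pm1}]^{\mathfrak S_n},\qquad \Pi(x)=\prod_{i\ne j}(t^*x_{ij};p,q)_\infty .
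\]

We use the following result \cite[Theorem 2.2 and Lemma 4.1]{LNS}. Let $0<q,t<1$. For each $\lambda\in\bZ^n$ with $\lambda_1\ge\dots\ge\lambda_n$, the operators $\cD^{(r)}$ have a formal joint eigenfunction $\cP_\lambda\in\bC[x^{\pm1}]^{\mathfrak S_n}[[p]]$, with eigenvalues $\vep^{(r)}_\lambda(p)\in\bC[[p]]$, which reduces to the Macdonald polynomial $P_\lambda$ at $p=0$. The joint eigenvalues at $p=0$ are distinct for distinct $\lambda$.

\begin{prop}\label{prop:hilbert}
The operators $\cD^{(r)}$ are symmetric and positive on $\cC$. Their Friedrichs extensions have a common orthonormal basis of eigenvectors. Along any real analytic path in the domain $0\le p<1$, $0<q<1$, $pq<t<1$, the joint eigenvalues, counted with multiplicity, can be arranged into real analytic functions. For fixed $q,t$, the Taylor series of these functions at $p=0$ are the $\vep^{(r)}_\lambda(p)$.
\end{prop}

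By the {\em joint spectrum} we mean the family of joint eigenvalues $(E_1,\ldots,E_n)$ of $(H_1,\ldots,H_n)$, counted with multiplicity.

\subsection{The instanton series}

Let $q_0=e^\ep$, $q_1$, $q_2$, $s_1,\ldots,s_n$ be variables, and put $q_3=1/(q_1q_2)$. If $\sV=\sum_\chi n_\chi\chi$ is a finite integer combination of monomials, we write $\sV^*=\sum_\chi n_\chi\chi^{-1}$. If the monomial $1$ does not occur in $\sV$, we set
\[
\sz(\sV)=\prod_\chi\Big(q_2^{1/2}\,\frac{1-\chi/q_2}{1-\chi}\Big)^{n_\chi}.
\]
To an $n$-tuple $\boldsymbol\lambda=(\lambda^{(1)},\ldots,\lambda^{(n)})$ of partitions we attach
\[
\sN=\sum_js_j,\qquad \sK=\sum_j\sum_{(k,l)\in\lambda^{(j)}}s_jq_1^kq_0^l,\qquad
\sS=\sN-(1-q_0)(1-q_1)\sK,\qquad
\sT=\frac{\sN\sN^*-\sS\sS^*}{(1-q_0)(1-q_1)}.
\]
Then $\sT$ is the tangent character of the instanton moduli space at a fixed point. It is a sum of $2n|\boldsymbol\lambda|$ monomials different from $1$ \cite{NY}. The instanton partition function with adjoint matter, and the average of a function $f$ of $\boldsymbol\lambda$, are the formal series
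\[
\cZ=\sum_{\boldsymbol\lambda}\fq^{|\boldsymbol\lambda|}\sz(\sT),\qquad
\br f=\cZ^{-1}\sum_{\boldsymbol\lambda}\fq^{|\boldsymbol\lambda|}\sz(\sT)f(\boldsymbol\lambda).
\]
Writing $\sS=\sum_\chi n_\chi\chi$, we take the Nekrasov--Shatashvili limits, coefficientwise in $\fq$:
\begin{equation}\label{eq:WY}
W=\lim_{\ep\to0}\ep\log\cZ,\qquad w_j=s_j\frac{\partial W}{\partial s_j},\qquad
Y(z)=\lim_{\ep\to0}\Big\langle\prod_\chi(1-\chi/z)^{n_\chi}\Big\rangle .
\end{equation}
The generating function of the Wilson loops is the following sum over all partitions $\mu$:
\begin{equation}\label{eq:wilson}
\cW(z)=(\fq;\fq)_\infty\,Y(z)\sum_\mu\prod_{(k,l)\in\mu}\fa(q_2^kq_3^lz/q_1),\qquad
\fa(z)=\fq\,\frac{Y(z/q_2)Y(z/q_3)}{Y(z)Y(q_1z)}.
\end{equation}
Let $\cR$ be the ring obtained from $\bC[q_1^{\pm1},q_2^{\pm1},s^{\pm1}]$ by inverting $1-q_1^k$ $(k\ne0)$ and $1-q_1^ks_i/s_j$ $(k\in\bZ,\ i\ne j)$. The next statement is familiar in gauge theory \cite{NPS,N2016}; we prove it along the way.

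\begin{prop}\label{prop:NS}
The limits \eqref{eq:WY} exist, $W\in\cR[[\fq]]$, and $\cW(z)=\sum_{r=0}^n(-1)^r\cW_rz^{-r}$ with $\cW_0=1$ and $\cW_r\in e_r(s)+\fq\,\cR[[\fq]]$.
\end{prop}

For instance,
\begin{equation}\label{eq:zeta}
W=\fq\,\frac{q_1(1-q_2)(1-q_3)}{1-q_1}\sum_j\prod_{k\ne j}\zeta(s_j/s_k)+O(\fq^2),\qquad
\zeta(\chi)=\frac{(1-\chi/q_2)(1-\chi/q_3)}{(1-\chi)(1-q_1\chi)}.
\end{equation}

\subsection{Exact quantization conditions}

For $\delta=(\delta_1,\ldots,\delta_n)$, we denote by $w_j(\delta)$ and $\cW_r(\delta)$ the above series evaluated at
\begin{equation}\label{eq:spec}
s_j=e^{-2\pi\delta_j/a},\qquad \fq=e^{-2\pi L/a},\qquad q_1=e^{-2\pi\ii b/a},\qquad q_3=e^{2\pi\ii g/a}.
\end{equation}
A superscript $\vee$ means that $a$ and $b$ are exchanged in \eqref{eq:spec}. With the scattering phase $\vartheta$ of the hyperbolic system \cite{R1997}, we put
\[
Z_j(\delta)=\ell\delta_j+\sum_{k=1}^n\vartheta(\delta_j-\delta_k),\qquad
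\vartheta(v)=\frac1\pi\int_0^\infty\frac{\sinh((a-g)y)\sinh((b-g)y)}{\sinh(ay)\sinh(by)}\,\sin(2vy)\,\frac{dy}y .
\]
The quantum numbers run over
\[
\cI=\big\{I\in(\bZ+\tfrac{n+1}2)^n\ \big|\ I_1>\dots>I_n\big\}.
\]
The {\em Bethe--Yang equations} are $Z_j(\delta)=I_j$. The {\em exact quantization conditions} are
\begin{equation}\label{eq:EQC}
Z_j(\delta)-\frac{w_j(\delta)+w_j^\vee(\delta)}{2\pi\ii}=I_j\qquad(j=1,\ldots,n).
\end{equation}
These are the conditions on the dual periods proposed in \cite{HSZ}, written in our own normalization.

\begin{thm}\label{thm:main}
Suppose that $b/a$ is Diophantine and $0<g<a+b$. Then there exist $L_0,c>0$, depending only on $n,a,b,g$, such that the following holds for $L\ge L_0$.

\smallskip\noindent$(1)$ The series $w_j(\delta)$, $w_j^\vee(\delta)$ and $\cW_r(\delta)$ converge absolutely on
\[
\cU=\{\delta\in\bR^n\mid \delta_j-\delta_{j+1}\ge1/(4\ell)\ \ (1\le j<n)\},
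\]
and $|w_j|+|w_j^\vee|\le e^{-cL}$ there.

\smallskip\noindent$(2)$ For each $I\in\cI$, the equations \eqref{eq:EQC} have exactly one solution $\delta(I)$ in $\cU$.

\smallskip\noindent$(3)$ The joint spectrum of $H_1,\ldots,H_n$ is simple, and it is parametrized bijectively by
\begin{equation}\label{eq:EI}
E_r(I)=\cW_r(\delta(I))\qquad(r=1,\ldots,n;\ I\in\cI).
\end{equation}
\end{thm}

Note that $L_0$ does not depend on the state. In particular, all levels satisfy the Bethe--Yang equations up to a uniform, exponentially small error, and \eqref{eq:zeta} gives the first finite size correction explicitly.

\begin{thm}\label{thm:allL}
Under the same assumptions, each function $L\mapsto E_r(I)$ in \eqref{eq:EI} extends real analytically to $0<L<\infty$. For every $L>0$, the family $(E_1(I),\ldots,E_n(I))_{I\in\cI}$ is the joint spectrum of $H_1,\ldots,H_n$, with the correct multiplicities.
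\end{thm}

By Proposition \ref{prop:hilbert}, the series $\vep^{(r)}_\lambda(p)$ in $p=e^{-2\pi a/L}$ and the series \eqref{eq:EI} in $e^{-2\pi L/a}$ and $e^{-2\pi L/b}$ therefore continue to the same spectrum, up to the factors in \eqref{eq:H}. This is the electric-magnetic duality discussed in \cite{HSZ}.

\subsection{Plan of this paper}

In Section \ref{sec:baxter} we prove Proposition \ref{prop:hilbert} and attach a solution of the Baxter equation to each eigenstate. In Section \ref{sec:rigid} we prove the uniqueness theorem for this equation and label the eigenstates by $\cI$. Section \ref{sec:formal} is algebraic: we solve the Baxter equation formally and identify $w_j$ with the logarithm of a ratio of residues of the solution. In Section \ref{sec:conv} we prove convergence. We then show that the product of two modular dual solutions, after periodization, loses all its poles when \eqref{eq:EQC} holds, which completes the proofs.

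\section{Hilbert space eigenfunctions and the Baxter equation}\label{sec:baxter}

\subsection{Proof of Proposition \ref{prop:hilbert}}

We represent $\psi$ by the antisymmetric function $f=\Delta\Pi\psi$, where $\Delta=\prod_{i<j}(x_i-x_j)$. The function
\[
\Omega(z)=\frac{(z;p,q)_\infty}{(1-z)\,(tz;p,q)_\infty(t^*z;p,q)_\infty(pq/z;p,q)_\infty}
\]
is holomorphic and nonzero for $pq<|z|\le1$. Let $q^Jx$ denote the point obtained by multiplying $x_i$ by $q$ for $i\in J$, and define $q^{J/2}x$ similarly.

Let $f_1,f_2$ correspond to $\psi_1,\psi_2\in\cC$. By $\Gamma(qz)=\theta(z)\Gamma(z)$, the term $J$ of $\br{\psi_1,\cD^{(r)}\psi_2}$ has the integrand $(t/q)^{\binom r2}\overline{f_1(x)}f_2(q^Jx)$ times a product over pairs $\{i,j\}$. A pair contributes $\Omega(qx_{ij})\Omega(x_{ji})$ if $i\in J$, $j\notin J$, and $\Omega(x_{ij})\Omega(x_{ji})$ if it is not separated by $J$. Moving the contours to $|x_i|=q^{-1/2}$ for $i\in J$, we obtain
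\begin{equation}\label{eq:form}
\br{\psi_1,\cD^{(r)}\psi_2}=(t/q)^{\binom r2}\fh_r(f_1,f_2),\qquad
\fh_r(f_1,f_2)=\sum_{|J|=r}\int_{\bT^n}\overline{f_1(q^{J/2}x)}\,f_2(q^{J/2}x)\,\Omega_J(x)\,d\omega .
\end{equation}
Here $\Omega_J$ is the product of $|\Omega(q^{1/2}x_{ij})|^2$ over the separated pairs and of $|\Omega(x_{ij})|^2$ over the other pairs. It is strictly positive, and real analytic in $x,p,q,t$. This proves symmetry and positivity.

The forms $\fh_r$ split according to the total degree in $x$. We fix this degree and work in the corresponding space of antisymmetric functions in $L^2(d\omega)$, with scalar product $(\cdot,\cdot)$. Let $N_r$ multiply $x^\mu$ by $-\min_{|J|=r}\sum_{j\in J}\mu_j$, and put $S_r=q^{N_r/2}$. The operator $S_r$ is compact for $0<r<n$ and scalar for $r=0,n$. We have $\fh_r(S_rf_1,S_rf_2)=(f_1,M_rf_2)$, where $M_r$ is bounded and positive with bounded inverse. Both $S_r$ and $M_r$ are real analytic in $(p,q,t)$ in operator norm. The inverse of the self-adjoint operator defined by $\fh_r$ is
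\[
R_r=S_rM_r^{-1}S_rM_0 .
\]

Fix $q,t$. Truncating the formal series $\Delta\Pi\cP_\lambda$ and $\vep^{(r)}_\lambda$ at order $p^N$, we get a function $\psi^N_\lambda\in\cC$ which solves all the eigenvalue equations up to $O(p^{N+1})$. So it is also a joint eigenvector of the $R_r$ up to $O(p^{N+1})$. The first nonzero Taylor coefficient of $[R_r,R_{r'}]$ at $p=0$ would therefore annihilate all $\Delta P_\lambda$. These span a dense subspace, so $[R_r,R_{r'}]=0$ for all $p$. As $R_1$ is compact and injective, a joint eigenbasis exists.

Now consider an analytic path of parameters. Near any of its points, each nonzero eigenvalue of $R_1$ gives an analytic Riesz projection of finite rank. On its range we apply Rellich's theorem \cite[Chapter II, \S6]{Kato} to $R_1,R_2,\ldots$ in turn, and get an analytic joint eigenbasis. A branch can thus be continued as long as its $R_1$-eigenvalue $\beta$ stays away from $0$. If $f$ is a normalized eigenvector, then $\|S_1^{-1}f\|^2\le C/\beta$, and hence $\|N_1f\|\le C(1+|\log\beta|)$. Differentiating along the path, and using $R_1f=\beta f$ and $S_1'=(q'/2q)N_1S_1$, we find
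\[
|\beta'|=|(M_0f,R_1'f)|\le C\beta(1+\|N_1f\|)\le C\beta(1+|\log\beta|)
\]
on compact parts of the path. So $\beta$ does not reach $0$, and all branches continue along the whole path.

Finally, at $p=0$ the joint eigenvalues are simple, and isolated in each degree. Hence the branch through $P_\lambda$ has the eigenvalues $\vep_\lambda^{(r)}(p)+O(p^{N+1})$, and its eigenvector is a multiple of $\psi_\lambda^N+O(p^{N+1})$, for every $N$.\qed

\begin{lem}\label{lem:free}
If $a=g$, the joint spectrum is $E_r=e_r(q^{I_1},\ldots,q^{I_n})$, $I\in\cI$.
\end{lem}
\begin{proof}
For $p=t$ we have $\Omega(z)^{-1}=(pqz;p,q)_\infty(pq/z;p,q)_\infty$. Hence $\Omega_J(x)=|\Pi_0(q^{J/2}x)|^{-2}$ with $\Pi_0=\prod_{i\ne j}(pqx_{ij};p,q)_\infty$. The forms $\fh_r$ are therefore diagonal in the basis $\Pi_0\det(x_i^{\mu_j})$, $\mu_1>\dots>\mu_n$, with eigenvalues $e_r(q^{\mu_1},\ldots,q^{\mu_n})$. Put $I_j=\mu_j-\frac{n-1}2$ and use \eqref{eq:H} and \eqref{eq:form}.
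\end{proof}

\subsection{The Baxter equation}

Suppose that $b<g<a+b$, so that $0<\gamma<a$. We use an additive variable $v=x+\ii y$. Let $\cX$ be the space of entire functions $F$ such that $F(v+\ii g)=F(v)$ and
\begin{equation}\label{eq:growth}
F(v)=O\Big(\exp\Big(\frac{\pi\ell}gx^2-\frac{\pi ng^*}{ab}|x|+\nu|x|\Big)\Big)\qquad\text{for every }\nu>0 .
\end{equation}
For $u\in\bC^n$ put $T_u(v)=\prod_j\sinh(\pi(v-u_j)/a)$. We call $u$ a {\em Baxter vector} if there is a nonzero $F\in\cX$ with
\begin{equation}\label{eq:baxter}
\sum_{m\in\bZ}\varsigma^m\,e^{\alpha(v+\ii m\gamma)^2}\,T_u(v+\ii m\gamma)\,F(v+\ii m\gamma)=0,\qquad \alpha=\frac{\pi\ell b}{g\gamma}.
\end{equation}

\begin{prop}\label{prop:baxter}
If $E_r=e_r(e^{-2\pi u_1/a},\ldots,e^{-2\pi u_n/a})$ $(r=1,\ldots,n)$ is a point of the joint spectrum, then $u$ is a Baxter vector.
\end{prop}
\begin{proof}
In Steps 1 and 2, $x$ and $y$ denote multiplicative variables. We put $X=\prod_ix_i$, $Y=\prod_iy_i$ and $K(x,y)=\prod_{i,k}\Gamma(x_i/y_k)/\Gamma(tx_i/y_k)$.

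\smallskip\noindent{\sl Step 1.} We claim that
\begin{equation}\label{eq:kernel}
\sum_{r=0}^n(-1)^r\theta(t^rX/Y)\,\cD^{(r)}_xK(x,y)=0 .
\end{equation}
Let $\phi_1(z)=\prod_k\theta(z/y_k)$, and complete it to a basis $\phi_1,\ldots,\phi_n$ of the holomorphic functions on $\bC^*$ with $\phi(pz)=Y(-z)^{-n}\phi(z)$. Put $\Delta_p=\prod_{i<j}x_i\theta(x_j/x_i)$. The function $\theta(X/Y)\Delta_p$ is antisymmetric and lies in this space in each variable, so it is a multiple of $\det(\phi_k(x_i))$. The coefficient of the term $J$ in $\cD^{(r)}$ is $\Delta_p(t^Jx)/\Delta_p(x)$, and $T_{q,x_i}K/K=\phi_1(x_i)/\phi_1(tx_i)$. Hence the left-hand side of \eqref{eq:kernel} is a multiple of
\[
\det\Big(\phi_k(x_i)-\frac{\phi_1(x_i)}{\phi_1(tx_i)}\,\phi_k(tx_i)\Big)_{i,k},
\]
whose first column vanishes.

\smallskip\noindent{\sl Step 2.} Keep $q,t$ fixed. Let $\psi$ be an analytic branch of eigenvectors of degree $d$, starting from $P_\lambda$ at $p=0$, with eigenvalues $\vep^{(r)}$ for $\cD^{(r)}$. For $t^*<c<1$ and $k\in\bZ$ define
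\[
B_k=c^{-d-nk}\iint K(cx,y)\,\overline{X^k\psi(x)}\,Y^k\psi(y)\,\ws(x)\ws(y)\,d\omega(x)d\omega(y).
\]
By homogeneity $B_k$ does not depend on $c$. Near each admissible value of $p$, all $B_k$ are holomorphic on a common disc, on which $|B_k|\le Cc^{-nk}$. We claim that
\begin{equation}\label{eq:B}
\sum_{r=0}^n\sum_{k\in\bZ}(-1)^{r+k}\,p^{\binom{l-k}2}\,t^{r(l-k)}q^{rk}\,\vep^{(r)}B_k=0\qquad(l\in\bZ).
\end{equation}
Let $p$ be so small that $t^*<cq$. Replace $x$ by $cx$ in \eqref{eq:kernel}, expand $\theta$ in its Laurent series, and integrate against $\overline{X^l\psi^N_\lambda(x)}\,Y^l\psi_\lambda^N(y)\ws(x)\ws(y)$. The function $K(cx,y)$ is holomorphic for $q\le|x_i|\le1$, so the computation \eqref{eq:form} allows us to move $\cD^{(r)}$ to the other factor. Since $\cD^{(r)}X^k=q^{rk}X^k\cD^{(r)}$, we get \eqref{eq:B} up to $O(p^{N+1})$, for every $N$. By analyticity, \eqref{eq:B} holds for all $p$.

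At $p=0$, the Cauchy formula for Macdonald polynomials \cite[VI (4.13)]{M} shows that $B_k\ne0$ for $k\ge-\lambda_n$. At the given value of $p$, let $\nu$ be the least order of vanishing among the $B_k$, and replace each $B_k$ by its $\nu$th Taylor coefficient. We obtain a nonzero sequence which satisfies \eqref{eq:B}, and $B_k=O(c^{-nk})$ for every $c\in(t^*,1)$.

\smallskip\noindent{\sl Step 3.} Put
\[
F(v)=\sum_{k\in\bZ}(-1)^kB_k\,(t^*)^{nk/2}\,e^{-\pi k^2/(g\ell)}\,e^{-2\pi kv/g}.
\]
The bounds on $B_k$ give $0\ne F\in\cX$. The function $T_u(v)$ is a multiple of $\sum_r(-1)^rE_re^{2\pi(r-n/2)v/a}$, with $E_0=1$. Let $\nu=l+\frac{n-1}2$. By Gaussian integration,
$\int_\bR e^{-\alpha y^2}T_u(\ii y)F(\ii y)e^{2\pi\ii\nu y/\gamma}dy$ is a multiple of
\[
\sum_{r,k}(-1)^{r+k}E_rB_k\exp\Big(-\frac\pi L\Big[ng^*k+\frac{ab}gk^2+ag\gamma\Big(\frac{r-n/2}a-\frac kg+\frac\nu\gamma\Big)^2\Big]\Big).
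\]
Up to terms depending only on $l$, the square bracket equals
\[
ak^2-ak(2l-1)-2\gamma rk+gr(2l+n-1)-\frac{g\gamma}a\,r(n-r).
\]
The same expression results from inserting \eqref{eq:pqt} and \eqref{eq:H} into \eqref{eq:B}. So all these integrals vanish. They are the Fourier coefficients of the left-hand side of \eqref{eq:baxter} on the imaginary axis.
\end{proof}

\section{Uniqueness for the Baxter equation}\label{sec:rigid}

In this section $b$ is fixed, $(a,g)$ ranges over a compact subset of $\{b<g<a+b\}$, and $L$ is large. All constants are independent of $L$ and $I$.

\subsection{The hyperbolic solution}

Let $S_2$ be the double sine function with periods $a,b$; see \cite{KK}, and \cite{R1997} for the equivalent hyperbolic gamma function. It is symmetric in $a,b$ and satisfies $S_2(z+b)=S_2(z)/2\sin(\pi z/a)$. Its zeros are at $-a\bN-b\bN$ and its poles at $a+b+a\bN+b\bN$. We put
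\[
\kappa(v)=\frac1{S_2(g+\ii v)S_2(-\ii v)} .
\]
This function is holomorphic and nonzero for $0<y<g$, and has simple poles at $0$ and $\ii g$. Moreover, $1/\kappa$ is holomorphic near the real axis. The functional equation, the integral representation and the asymptotics of $S_2$ give
\begin{gather}
\frac{\kappa(v+\ii b)}{\kappa(v)}=-\frac{\sinh(\pi v/a)}{\sinh(\pi(v-\ii\gamma)/a)},\qquad
\frac{\kappa(v+\ii g)}{\kappa(v)}=-e^{2\pi\ii\vartheta(v)},\label{eq:kappa}\\
|\kappa(x+\ii y)|\sim e^{-\pi g^*|x|/(ab)}\qquad(x\to\pm\infty),\label{eq:kappaas}
\end{gather}
the latter uniformly for bounded $y$. The functions $\vartheta$ and $\vartheta'$ are holomorphic and bounded in a strip around $\bR$. For $u\in\bC^n$ we set
\[
\kappa_u(v)=\prod_j\kappa(v-u_j),\qquad F_u(v)=e^{\pi\ell v(v-\ii g)/g}\kappa_u(v).
\]
By \eqref{eq:kappa},
\begin{equation}\label{eq:twoterm}
e^{\alpha v^2}T_u(v)F_u(v)+\varsigma\,e^{\alpha(v-\ii\gamma)^2}T_u(v-\ii\gamma)F_u(v+\ii b)=0 .
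\end{equation}

The Jacobian matrix of $Z=(Z_1,\ldots,Z_n)$ is $\ell\cdot\mathrm{id}+O(1)$. So for large $L$ the Bethe--Yang equations $Z(u)=I$ have a unique real solution $u^I$, and $u^I_j-u^I_{j+1}\ge1/(2\ell)$. This holds for all $0<g<a+b$. We introduce the polydiscs
\[
U_I=\{u\in\bC^n\mid |u-u^I|\le1/(20\ell)\}.
\]
On $U_I$ we have $|Z(u)-I|\le1/10$; in particular the $U_I$ are disjoint.

\subsection{The uniqueness theorem}

\begin{prop}\label{prop:rigid}
For large $L$, each $U_I$ contains at most one Baxter vector $u$, and $|u-u^I|\le e^{-cL}$ for it.
\end{prop}
\begin{proof}
We fix a small $\eta>0$ and an index $j$, and put $\se=e^{-\pi\ell\eta/2}$ and $h(x)=\cosh((x-u_j^I)/b)$. For $f$ holomorphic on $\eta\le y\le g-\eta$, let $\|f\|$ be the supremum of $|f(v)|/h(x)$ on this strip. For $F\in\cX$ put $\|F\|_*=\|F/F_{u^I}\|$, which is finite by \eqref{eq:growth}. The bounds below hold for all $u$ in the polydisc with center $u^I$ and radius $1/(10\ell)$. By Cauchy's inequality, differentiating them in $u\in U_I$ costs a factor $C\ell$.

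\smallskip\noindent{\sl Step 1.} Let $\phi$ be the even $g$-periodic function with $\phi(y)=y(g-y)$ on $[0,g]$. For $F\in\cX$ and all $v$,
\begin{equation}\label{eq:Fbound}
|F(v)|\le C\|F\|_*\,h(x)\,|\kappa_{u^I}(x+\ii g/2)|\,\exp\Big(\frac{\pi\ell}g\big(x^2+\max\{\phi(y),g\eta\}\big)\Big).
\end{equation}
For $\eta\le y\le g-\eta$ this follows from \eqref{eq:kappaas}. For $|y|\le\eta$, apply the maximum principle to
\[
\frac{F(v)e^{-\pi\ell v^2/g}}{\kappa_{u^I}(v+\ii g/2)\cosh((v-u^I_j)/b)} .
\]

\smallskip\noindent{\sl Step 2.} Let $\cK_uF$ be the sum of the terms $m\ne0,-1$ in \eqref{eq:baxter}, divided by $e^{\alpha v^2}T_u(v)F_u(v)$. With $f=F/F_u$, the identity \eqref{eq:twoterm} and $F(v-\ii\gamma)=F(v+\ii b)$ turn \eqref{eq:baxter} into
\begin{equation}\label{eq:feq}
f(v+\ii b)-f(v)=\cK_uF(v).
\end{equation}
We claim that, for every $F\in\cX$,
\begin{equation}\label{eq:Kbound}
|\cK_uF(v)|\le C\se^3\|F\|_*\,h(x)\qquad(3\eta/4\le y\le\gamma-3\eta/4).
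\end{equation}
In this strip the ratios $T_u(v+\ii m\gamma)/T_u(v)$ are uniformly bounded. By \eqref{eq:Fbound}, the term $m\ge1$ is at most $C\|F\|_*h(x)\exp(\pi\ell\phi_m(y)/g)$, where
\[
\phi_m(y)=\max\{\phi(y+m\gamma),g\eta\}-\phi(y)-b(2my+m^2\gamma).
\]
The term $-1-m$ obeys the same bound with $\gamma-y$ in place of $y$, because $\phi(y)-by^2/\gamma=gy(\gamma-y)/\gamma$. The function $\phi$ is subadditive and $\phi(\gamma)=b\gamma\ge g\eta$. Hence
\[
\phi_m(y)\le-2bmy-b\gamma m(m-1).
\]
For $y\le b/2$ we have the exact value $\phi_1(y)=-2gy$. If $\eta$ is small, these two facts give $\phi_m(y)\le-3g\eta m/2$ for all $m\ge1$, and \eqref{eq:Kbound} follows.

\smallskip\noindent{\sl Step 3.} Given $v$ with $\eta\le y\le g-\eta$, we can choose $y_0\in[3\eta/4,\gamma-3\eta/4]$ with $\eta/4\le y-y_0\le b-\eta/4$. Cauchy's formula reads
\[
f'(v)=\frac1{2\pi\ii}\int_{\Im v'=y_0}\big(f(v')-f(v'+\ii b)\big)\frac{(\pi/b)^2\,dv'}{\sinh^2(\pi(v'-v)/b)} .
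\]
Put $v_j=u_j^I+\ii g/2$. Integrating from $v_j$, we get
\begin{equation}\label{eq:osc}
\|f-f(v_j)\|\le C\sup_{3\eta/4\le y\le\gamma-3\eta/4}\frac{|f(v+\ii b)-f(v)|}{h(x)} .
\end{equation}
Let $u\in U_I$ be a Baxter vector, with function $F$. By \eqref{eq:feq}, \eqref{eq:Kbound} and \eqref{eq:osc}, we have $\|f-f(v_j)\|\le C\se^3\|f\|$. So $f(v_j)\ne0$, and after normalizing $f(v_j)=1$,
\begin{equation}\label{eq:f1}
\|f-1\|\le C\se^3 .
\end{equation}
Let $\tilde u\in U_I$ be another Baxter vector, with $\tilde F$ and $\tilde f=\tilde F/F_{\tilde u}$ normalized in the same way. Then $\|F-\tilde F\|_*\le C\|f-\tilde f\|+C\ell|u-\tilde u|$. Applying \eqref{eq:osc} to $f-\tilde f$ and absorbing the term $C\se^3\|f-\tilde f\|$, we obtain
\begin{equation}\label{eq:f2}
\|f-\tilde f\|\le C\ell\,\se^3|u-\tilde u| .
\end{equation}

\smallskip\noindent{\sl Step 4.} It remains to use that $F$ has no poles. Consider the linear functional
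\[
\Phi_u(f)=\frac{e^{\pi\ii\ell u_j}}{2\pi\ii}\bigg[\int_{y=-\eta}f(v+\ii g)\,e^{\pi\ii\ell v}\,\frac{\kappa_u(v+\ii g)}{\kappa_u(v)}\,\frac{e^{-(v-u_j)^2}}{v-u_j}\,dv
-\int_{y=\eta}f(v)\,e^{-\pi\ii\ell v}\,\frac{e^{-(v-u_j)^2}}{v-u_j}\,dv\bigg].
\]
It satisfies $|\Phi_u(f)|\le C\se^{-2}\|f\|$. If $f=F/F_u$ with $F\in\cX$, both integrands equal
\[
\frac{F(v)\,e^{-\pi\ell v^2/g-(v-u_j)^2}}{(v-u_j)\kappa_u(v)},
\]
which is holomorphic for $|y|\le\eta$. Hence $\Phi_u(f)=0$. For $f=1$, we move each contour to the other line and use \eqref{eq:kappa}:
\[
\Phi_u(1)=1-e^{2\pi\ii(Z_j(u)-I_j)}+O(\se^2).
\]
The map $z\mapsto e^{2\pi\ii z}$ is bi-Lipschitz on $|z|\le1/10$. So \eqref{eq:f1} gives $|Z_j(u)-I_j|\le C\se$. Next,
\[
0=\Phi_u(f)-\Phi_{\tilde u}(\tilde f)=\Phi_u(1)-\Phi_{\tilde u}(1)+\Phi_u(f-\tilde f)+(\Phi_u-\Phi_{\tilde u})(\tilde f-1),
\]
and \eqref{eq:f1}, \eqref{eq:f2} give $|Z_j(u)-Z_j(\tilde u)|\le C\ell\,\se\,|u-\tilde u|$. Both inequalities hold for every $j$. Since $|Z(u)-Z(\tilde u)|\ge\ell|u-\tilde u|/2$ on $U_I$, the proposition follows.
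\end{proof}

\begin{prop}\label{prop:label}
For large $L$, each $U_I$ contains exactly one Baxter vector $u(I)$. The joint spectrum consists of the points $E_r=e_r(e^{-2\pi u_1(I)/a},\ldots,e^{-2\pi u_n(I)/a})$, $I\in\cI$, each taken once.
\end{prop}
\begin{proof}
Keep $b,g,L$ fixed, and move $a$ from $g$ to its given value. At $a=g$ we have $\vartheta=0$ and $u^I=I/\ell$. By Lemma \ref{lem:free}, the analytic branches of joint eigenvalues can be labeled by $\cI$, so that the branch $I$ starts at $e_r(e^{-2\pi u^I/a})$. Consider the set of $a$ for which this branch has the form $e_r(e^{-2\pi u/a})$ with $u\in U_I$. It is closed. It is also open, because by Propositions \ref{prop:baxter} and \ref{prop:rigid} such a $u$ lies in the interior of $U_I$, and the roots of a polynomial vary continuously. So it is the whole interval.
\end{proof}

\section{Formal solution of the Baxter equation}\label{sec:formal}

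In this section $\fq$ is a formal variable. We take $q_1,q_2,s_1,\ldots,s_n$ to be multiplicatively independent complex numbers with $|q_1|<1$. The final statements are identities of rational functions, and will be specialized later.

\subsection{The Nekrasov--Shatashvili limit}

Fix $M\ge1$ and restrict all sums to partitions with at most $M$ rows. This changes nothing modulo $\fq^{M+1}$. Put
\[
\xi_{j,k}=s_jq_1^kq_0^{\lambda_k^{(j)}}\quad(k\ge0),\qquad
\sigma_{j,k}=\ep\,(\lambda^{(j)}_{k-1}-\lambda^{(j)}_k)\quad(1\le k\le M).
\]
Then $\xi_{j,k}=s_jq_1^k\exp(\sum_{l>k}\sigma_{j,l})$. With $\sX_{j,k}=\sum_{l<k}\xi_{j,l}$ we have
\begin{equation}\label{eq:S}
\sS=\sum_j\sS_j,\qquad \sS_j=(1-q_1)\sX_{j,M}+s_jq_1^M=(1-q_1)\sum_{k\ge0}\xi_{j,k}.
\end{equation}

\begin{lem}\label{lem:limit}
There are series $\sigma^\circ_{j,k}\in\cR[[\fq]]$, of exact order $k$ in $\fq$, such that $\lim_{\ep\to0}\br f=f(\sigma^\circ,0)$ for every function $f(\sigma,\ep)$ holomorphic near $0$. At $\sigma=\sigma^\circ$,
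\begin{equation}\label{eq:crit}
\fq^k\,\sz\big(\sX_{j,k}\sS^*+q_1^{-1}\sS\,\sX_{j,k}^*\big)=1\qquad(1\le k\le M).
\end{equation}
\end{lem}
\begin{proof}
Increasing $\sigma_{j,k}$ by $\ep$ adds $\sX=\sX_{j,k}$ to $\sK$, and adds to $\sT$ the sum
\[
\sX\sS^*+(q_0q_1)^{-1}\sS\sX^*-(1-q_0^{-1})(1-q_1^{-1})\sX\sX^* .
\]
We collect the monomials which become $1$ at $(\sigma,\ep)=0$. With $\Sigma=k-\sum_{l=1}^{k-1}e^{-\sigma_{j,l}}$, the three terms contribute $\Sigma$, $q_0^{-1}(e^{-\sigma_{j,k}}-\Sigma)$ and $-(1-q_0^{-1})\Sigma$. The total is the single monomial $e^{-\sigma_{j,k}-\ep}$. So $\sz(\sT)$ gets multiplied by $G_{j,k}(\sigma,\ep)/(\sigma_{j,k}+\ep)$, where $G_{j,k}$ is holomorphic and nonzero at $0$, with Taylor coefficients in $\cR$. Shifting the summation index gives
\[
\br{\sigma_{j,k}\,f(\sigma,\ep)}=\fq^k\br{G_{j,k}(\sigma,\ep)\,f(\sigma+\ep\,\mathbf 1_{j,k},\ep)},
\]
where $\mathbf 1_{j,k}$ is the unit vector. Any $f$ can be written as $f(0,\ep)+\sum\sigma_{j,k}f_{j,k}$. By induction on the order in $\fq$, these relations show that $\br f$ is regular at $\ep=0$, and they determine its value there. At $\ep=0$ they are satisfied by evaluation at the formal solution $\sigma^\circ$ of $\sigma_{j,k}=\fq^kG_{j,k}(\sigma,0)$. The last equation is \eqref{eq:crit}.
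\end{proof}

Since $\fq\partial_\fq(\ep\log\cZ)=\br{\sum k\sigma_{j,k}}$, the limit $W$ exists and lies in $\cR[[\fq]]$. The induction also shows that the coefficients of $\ep\log\cZ$ are jointly holomorphic in $(\ep,s)$. From now on we put $\sigma=\sigma^\circ$ and define
\[
Q(z)=\prod_{j}\prod_{k\ge0}(1-\xi_{j,k}/z),\qquad
\Lambda_i(z)=\frac{Q(q_{i'}z)\,Q(q_{i''}z)}{Q(z)\,Q(z/q_i)}\qquad(\{i,i',i''\}=\{1,2,3\}).
\]
A superscript $0$ denotes the value at $\fq=0$. By Lemma \ref{lem:limit} and \eqref{eq:S}, $Y(z)=Q(z)/Q(z/q_1)$. Hence
\[
\fa(z)=\fq\prod_{i=1}^3\frac{Q(z/q_i)}{Q(q_iz)}=\fq\,\frac{\Lambda_i(q_iz)}{\Lambda_i(z)}\qquad(i=1,2,3).
\]

\begin{lem}\label{lem:bethe}
We have $\fa(\xi_{j,k})=-1$ for $0\le k<M$, and
\begin{equation}\label{eq:wj}
\frac{\fq^M\Lambda_1(q_1^Mz)}{\Lambda_1^0(z)}\bigg|_{z=s_j}=e^{-w_j}.
\end{equation}
\end{lem}
\begin{proof}
Extend the function $\zeta$ of \eqref{eq:zeta} multiplicatively to sums of monomials. Then $\sz(\sV+q_1^{-1}\sV^*)=\zeta(\sV)$ and $\Lambda_1(z)=\prod_{j,k}\zeta(\xi_{j,k}/z)$. It follows that $\fa(z)=\fq\,\sz(z\sS^*+\sS/(q_1z))$.

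Dividing two consecutive equations \eqref{eq:crit}, we get $\fq\,\sz(\xi\sS^*+\sS/(q_1\xi))=1$ for $\xi=\xi_{j,k}$. In this sum the monomials $1$ and $-1$ have canceled. In $\fa(z)$ they appear as $z/\xi-\xi/z$, and contribute a factor which tends to $-1$ as $z\to\xi$. This proves the first claim.

For the second, replace $s_j$ by $q_0s_j$. The ratio of the new partition function to the old one tends to $e^{w_j}$. It also equals $\br{\sz(\sT'-\sT)}$, where $\sT'$ is the new tangent character. The difference $\sT'-\sT$ is a finite sum of monomials involving ratios $(s_i/s_j)^{\pm1}$, $i\ne j$, so Lemma \ref{lem:limit} applies. At $q_0=1$, by \eqref{eq:S},
\[
\sT'-\sT=\frac{\sS_j\sS^*-\sS\sS_j^*-s_j\sN^*+\sN/s_j}{1-q_1}
=\big(\sX_{j,M}\sS^*+q_1^{-1}\sS\sX_{j,M}^*\big)+\big(\sV+q_1^{-1}\sV^*\big),
\]
where $\sV=(\sN-q_1^{-M}\sS)/(s_j(1-q_1))$. By \eqref{eq:crit}, $e^{w_j}=\fq^{-M}\zeta(\sV)$. Finally, $\zeta(\sV)$ is the value of $\Lambda_1^0(z)/\Lambda_1(q_1^Mz)$ at $z=s_j$.
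\end{proof}

As $M\to\infty$, all these series converge in the $\fq$-adic topology.

\subsection{Two sums over Young diagrams}

For $\{i,i',i''\}=\{1,2,3\}$, we regard a Young diagram $\mu$ as the set of monomials $\chi=q_{i'}^lq_{i''}^k$, $(k,l)\in\mu$. Thus its rows run in the direction $q_{i'}$. Define
\[
\cT_i(z)=\sum_\mu t_i(\mu;z),\qquad t_i(\mu;z)=\frac{Q(q_iz)}{Q(z)}\prod_{\chi\in\mu}\fa(\chi z).
\]
The sum does not depend on the order of $i',i''$, and $\cW(z)=(\fq;\fq)_\infty\cT_1(z/q_1)$. Telescoping along a row of length $N\ge\mu_0$ placed on top of $\mu$ gives
\begin{equation}\label{eq:row}
t_i((N,\mu);z)=\fq^N\Lambda_{i'}(q_{i'}^Nz)\,t_i(\mu;q_{i''}z).
\end{equation}
Telescoping over the whole diagram gives
\begin{equation}\label{eq:corner}
t_i(\mu;z)=\fq^{|\mu|}\prod_{\chi\ \mathrm{addable}}\frac{Q(q_i\chi z)}{Q(\chi z)}\prod_{\chi\ \mathrm{removable}}\frac{Q(\chi z/q_i)}{Q(\chi z)} .
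\end{equation}

\begin{lem}\label{lem:bilinear}
$\displaystyle\sum_{m\in\bZ}(-1)^m\fq^{\binom m2}\,\cT_1(q_2^{1-m}z)\,\cT_2(q_1^mz)=0$.
\end{lem}
\begin{proof}
Let the rows run in the direction $q_3$ in both sums. The terms are indexed by triples $(m,\mu,\nu)$, with $\mu$ belonging to $\cT_1$ and $\nu$ to $\cT_2$. By \eqref{eq:row}, the terms
\[
(m,\ \mu,\ (N,\nu))\qquad\text{and}\qquad(m+1,\ (N-m,\mu),\ \nu)
\]
cancel whenever $N\ge\nu_0$ and $N-m\ge\mu_0$. A triple $(m,\mu,\nu)$ has the first form exactly when $\nu_0-m\ge\mu_0$, and the second form exactly when $\nu_0-m<\mu_0$. So all terms cancel in pairs.
\end{proof}

\begin{lem}\label{lem:poles}
In the limit $M\to\infty$, the coefficients of $\cT_1$ are holomorphic on $\bC^*$. Those of $\cT_2$ have at most simple poles, located at $s_jq_1^m$ $(m\in\bZ)$, and
\begin{equation}\label{eq:residue}
\cT_2(z)-\fq^{-m}e^{-w_j}\,\Lambda_1^0(q_1^{-m}z)\,\cT_2(q_3z)\quad\text{is regular at }z=s_jq_1^m .
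\end{equation}
\end{lem}
\begin{proof}
Fix $z_0\in\bC^*$ and work in $\cO=\bC[[z-z_0,\fq]]$. The series $Q(\chi z)$ is a unit of $\cO$ unless $\chi z_0=s_jq_1^k$ for some $j$ and $k\ge0$. In that case it is a unit times $z-\xi_{j,k}/\chi$, and we call $\chi$ a singular box of index $k$. The series $\xi_{j,k}q_1^{-k}$ $(0\le k\le M)$ are pairwise distinct, since $\sigma^\circ_{j,k}$ has exact order $k$. So as long as all indices are at most $M$, the denominator of \eqref{eq:corner} is a unit times a product of distinct linear factors.

Let $\chi$ be a singular box of index $k<M$ which is addable to $\mu$. Then the residues of $t_i(\mu;z)$ and $t_i(\mu\cup\chi;z)=t_i(\mu;z)\fa(\chi z)$ at $z=\xi_{j,k}/\chi$ cancel, by Lemma \ref{lem:bethe}. If the residue of a finite sum of terms vanishes, the corresponding linear factor divides its numerator in $\cO$.

For $\cT_1$, the singular boxes lie on a single diagonal, and their indices are bounded. Each diagram has at most one addable or removable box on that diagonal. So for large $M$ the singular terms group into pairs, each with sum in $\cO$.

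For $\cT_2$, let the rows run in the direction $q_1$. Singular boxes occur only if $z_0=s_jq_1^mq_3^{-l}$ with $l\ge0$. They then lie in row $l$, and the box in column $k$ has index $m+k$. Take $N$ large and $M=m+N$, and let $\cT_2^N$ be the sum over the diagrams with rows of length at most $N$. Fix all rows except row $l$, and sum over the length of that row. All residues cancel, except the one from an addable box in column $N$. Such a box exists only if $l=0$ and $\mu_0=N$. Its pole is exactly at $z_0$, since $\xi_{j,M}=s_jq_1^M$. Thus $\cT_2^N\in\cO$ if $l\ge1$, and $(z-z_0)\cT_2^N\in\cO$ if $l=0$.

In the latter case, \eqref{eq:row} shows that the terms with $\mu_0=N$ add up to $\fq^N\Lambda_1(q_1^Nz)\cT_2^N(q_3z)$, where the last factor lies in $\cO$. We compute the residue at $z_0$ from \eqref{eq:wj} and let $N\to\infty$. This gives \eqref{eq:residue}.
\end{proof}

Put $P(z)=Y^0(z)=\prod_j(1-s_j/z)$, and define
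\[
A(z)=(\fq;\fq)_\infty\frac{\cT_2(z)}{\cT_2^0(z)}=\sum_{k\ge0}\fq^kA_k(z),\qquad
\rho_m(z)=\frac{\cT_2^0(q_1^mz)}{\cT_2^0(z)} .
\]
The functions $A_k$ and $\rho_m$ are rational, $A_0=1$, and
\[
\rho_1(z)=\frac{P(z/q_3)}{P(q_1z)},\qquad\rho_{m+1}(z)=\rho_m(z)\rho_1(q_1^mz).
\]
We have $\fa(0)=\fa(\infty)=\fq$, so both $\cW(z)/P(z)$ and $A(z)$ equal $1$ at $z=0$ and $z=\infty$. Their Taylor coefficients at $\infty$ lie in $\cR[[\fq]]$. Together with Lemma \ref{lem:poles}, this proves Proposition \ref{prop:NS}. We collect what will be needed about $A$.

\begin{prop}\label{prop:A}
$(1)$ $A_k(z)\prod_{m=1}^kP(q_1^mz)P(q_1^{-m}z/q_3)$ is a polynomial in $1/z$ over $\cR$, of degree at most $2nk$.

\smallskip\noindent$(2)$ We have
\begin{equation}\label{eq:Aeq}
\sum_{m\in\bZ}(-1)^m\fq^{\binom m2}\,\cW(q_2^{-m}z/q_3)\,\rho_m(z)A(q_1^mz)=0 .
\end{equation}

\noindent$(3)$ The series $\rho_m(z)A(q_1^mz)$ is regular at $z=s_j$ and at $z=q_3s_j$. Its values $A^+_{j,m}$ and $A^-_{j,m}$ at these points satisfy
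\begin{equation}\label{eq:Apm}
\fq^mA^+_{j,m}=e^{-w_j}A^-_{j,m}\qquad(m\in\bZ).
\end{equation}
\end{prop}
\begin{proof}
Part (2) is Lemma \ref{lem:bilinear}. The function $\cT_2^0(z)=Q^0(q_2z)/Q^0(z)$ has simple poles at $s_jq_1^m$ $(m\ge0)$ and simple zeros at $q_3s_jq_1^m$ $(m\ge1)$. Since $\Lambda_1^0(z)=\cT_2^0(z)/\cT_2^0(q_3z)$, part (3) is Lemma \ref{lem:poles}. The only possible poles of $A$ are simple ones at $s_jq_1^{-m}$ and $q_3s_jq_1^m$, $m\ge1$. The residues there are multiples of $A^+_{j,-m}$ and $A^-_{j,m}$, which are $O(\fq^m)$ by \eqref{eq:Apm}. This gives (1).
\end{proof}

By specialization, Proposition \ref{prop:A} remains true for $|q_1|=|q_3|=1$, provided that $q_1$ is not a root of unity, $q_3\notin q_1^\bZ$, and the $|s_j|$ are distinct.

\section{Convergence and cancellation of poles}\label{sec:conv}

\subsection{Convergence of the instanton series}

In this subsection $q_1$ is fixed, with $|q_1|=1$ and $|1-q_1^m|\ge c|m|^{-\nu}$ for $m\ne0$. We assume that
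\[
\big|\log|s_i/s_j|\big|\ge d\quad(i\ne j),\qquad 0<d\le1/2 .
\]
The constants do not depend on $s$ or $d$. We use the holomorphic implicit function theorem in the following quantitative form. Suppose that a holomorphic map of a Banach space variable and a complex parameter vanishes at the origin. Suppose also that its bound, the reciprocal radius of its domain, and the norm of the inverse of its linearization are all at most $d^{-C}$. Then it has a holomorphic zero of norm at most $1$ on a disc of radius $d^{C'}$. The Taylor series of this zero is the unique formal solution.

\begin{lem}\label{lem:convW}
For $1/2\le|q_3|\le2$ and $|\fq|\le d^C$ we have $\cW(z)=\prod_j(1-s_je^{\tau_j}/z)$, where $\tau_j$ is holomorphic in $(\fq,q_3,s)$ and $|\tau_j|\le d^{-C}|\fq|$. If $\fq>0$ and $|q_3|=1$, then $\tau_j(\bar s)=\overline{\tau_j(s)}$.
\end{lem}
\begin{proof}
We first define $\tau_j$ as a formal series and take $q_3$ generic. Replace $z$ by $q_1^kz$ in \eqref{eq:Aeq}, multiply by $\rho_k(z)$, and put $z=q_3s_j$. This gives
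\[
\sum_m(-1)^m\fq^{\binom m2}\,\cW(q_2^{-m}q_1^ks_j)\,A^-_{j,k+m}=0\qquad(k\in\bZ).
\]
By \eqref{eq:Apm}, $\varphi_j(z)=\sum_k\fq^{-k/2}A^-_{j,k}z^k$ lies in $1+\fq^{1/2}\bC[z^{\pm1}][[\fq^{1/2}]]$. The series $h_j(z)=\log(\varphi_j(z/q_1)/\varphi_j(z))$ has no constant term in $z$. With $\Theta(z)=\sum_m(-1)^m\fq^{m^2/2}z^m$, the recurrence becomes
\begin{equation}\label{eq:floquet}
\sum_{r=0}^n(-1)^re_r(s_1e^{\tau_1},\ldots,s_ne^{\tau_n})\,s_j^{-r}\,\Theta(q_3^rz)\exp\Big(\sum_{i=0}^{r-1}h_j(q_1^{-i}z)\Big)=0\qquad(j=1,\ldots,n).
\end{equation}
We regard these as equations for the $n$ continuous functions $\tau_j+h_j$ on $|z|=1$, where $\tau_j$ is the mean value. After dividing the $j$th equation by $\prod_k\max\{1,|s_k/s_j|\}$, the left-hand sides are uniformly bounded on the unit ball. Before this division, their linearization at $\fq=0$ is
\[
-\prod_{k\ne j}(1-Ds_k/s_j)\,(\tau_j+h_j),\qquad Dh(z)=h(z/q_1).
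\]
Since $D$ is an invertible isometry, the normalized linearization has an inverse of norm at most $Cd^{-n}$. The implicit function theorem, with parameter $\fq^{1/2}$, now applies for all $q_3$ in the annulus. The resulting $\tau_j$ agrees with the formal series for generic $q_3$, hence for all $q_3$; in particular it is a series in $\fq$. The last claim follows by conjugating \eqref{eq:floquet}, since $\Theta$ is real on the unit circle.
\end{proof}

\begin{lem}\label{lem:convA}
Suppose that $|q_3|=1$ and $|1-q_3q_1^m|\ge c_0(1+|m|)^{-2}$ for all $m\in\bZ$. Let
\[
\cV_d=\big\{z\in\bC\cup\{\infty\}\ \big|\ |\log|z/s_j||\ge d/4\ \text{ for all }j\big\}.
\]
Then $|A_k|\le d^{-Ck}$ on $\cV_d$, and the coefficient of $\fq^k$ in $A^\pm_{j,m}$ is at most $d^{-C(k+|m|)}$ in modulus. Here $C$ may depend on $c_0$.
\end{lem}
\begin{proof}
Put $h(z)=\log(A(q_1z)/A(z))$, and divide \eqref{eq:Aeq} by $P(z/q_3)A(z)$. We obtain an equation for $h$ which reduces to $1-e^h=0$ at $\fq=0$. On $\cV_{d/2}$, the coefficient of its $m$th term is at most $|\fq|^{\binom m2}d^{-C(1+|m|)}$. We apply the implicit function theorem in the space of bounded holomorphic functions on the interior of $\cV_{d/2}$. It shows that $h$ converges there, with $|h|\le d^{-C}|\fq|$ for $|\fq|\le d^C$.

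On each component of $\cV_{d/2}$, write $h=\sum_mh^{(m)}z^m$. Up to a term independent of $z$, $\log A$ equals $\sum_{m\ne0}h^{(m)}z^m/(q_1^m-1)$. By the Diophantine condition this sum is at most $d^{-C}|\fq|$ on the corresponding component of $\cV_d$. Hence a bound $|A_k|\le d^{-Ck}$ at one point of a component of $\cV_d$ extends to the whole component, with a larger $C$. The bound holds at $z=\infty$.

Suppose that it holds on a boundary circle $|z|=|s_j|e^{d/4}$. By Proposition \ref{prop:A}\,(1), $A_k$ has at most $2nk$ poles inside this circle, all on the circles $|z|=|s_i|$. Let $\mathsf B_k$ be the Blaschke product of the disc with zeros at these poles. By the maximum principle,
\begin{equation}\label{eq:blaschke}
|A_k\mathsf B_k|\le d^{-Ck}\qquad(|z|\le|s_j|e^{d/4}).
\end{equation}
On $|z|=|s_j|e^{-d/4}$ every Blaschke factor has modulus at least $cd$. So the bound passes to the next component, and after $n$ steps it holds on all of $\cV_d$.

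To estimate $A^\pm_{j,m}$ we use \eqref{eq:blaschke}, and bound $\rho_m(z)/\mathsf B_k(q_1^mz)$ at $z=s_j$ and $z=q_3s_j$. This is a product of $O(N)$ factors, where $N=k+|m|$. Each factor belonging to some $s_i$ with $i\ne j$ is at most $C/d$. Among those belonging to $s_j$, a vanishing denominator is canceled by a zero of $\rho_m$. The other denominators form a bounded number of products of the form $\prod_l|1-\omega q_1^l|$, with $\omega\in\{1,q_3^{\pm1}\}$, over distinct $l$ with $|l|\le N$. So it suffices to show that
\[
\prod_{|l|\le N,\ \omega q_1^l\ne1}\min\{1,|1-\omega q_1^l|\}\ge c^N .
\]
Write $q_1=e^{2\pi\ii\beta}$, and choose by Dirichlet's theorem a reduced fraction $m_1/m_2$ with $m_2\le N$ and $|\beta-m_1/m_2|\le1/(m_2N)$. The Diophantine condition gives $N\le Cm_2^\nu$. For $m_2$ consecutive values of $l$, the points $\omega q_1^l$ lie within angular distance $2\pi/m_2$ of the vertices of a regular $m_2$-gon. Apart from at most six of the corresponding factors, their product is therefore at least $c^{m_2}$. Each exceptional factor is at least $cN^{-\nu-2}\ge c^{m_2}$. As there are $O(N/m_2)$ such blocks, the claim follows.
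\end{proof}

\begin{lem}\label{lem:convw}
For $1/2\le|q_3|\le2$, the coefficient of $\fq^k$ in $w_j$ is at most $d^{-Ck}$ in modulus.
\end{lem}
\begin{proof}
We have $e^{w_j}=A^-_{j,0}/A^+_{j,0}$. So Lemma \ref{lem:convA}, with $c_0$ small, gives the bound for $q_3$ in a fixed subset of the unit circle of positive measure. By the definition of $\cZ$, the coefficient is a Laurent polynomial in $q_3$ of degree at most $nk$. The Remez inequality extends the bound to the whole circle, and the maximum principle extends it to the annulus. Each step costs a factor $C^k$.
\end{proof}

We now assume that $b/a$ is Diophantine, and apply these lemmas to \eqref{eq:spec} and to its dual, with $d$ of order $1/\ell$. The nomes $\fq$ and $\fq^\vee$ are exponentially small in $L$, whereas the radii of convergence are at least $\ell^{-C}$. So for large $L$ the series $w_j$, $w_j^\vee$ and $\tau_j$ converge, and are $O(e^{-cL})$, on the domain $\Re(\delta_j-\delta_{j+1})>1/(8\ell)$. Their first derivatives in $\delta$ are $O(e^{-cL})$ on each $U_I$. This proves Theorem \ref{thm:main}\,(1).

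By the contraction principle, \eqref{eq:EQC} has exactly one solution $\delta(I)$ in $U_I$. It satisfies $|\delta(I)-u^I|\le e^{-cL}$, and it depends real analytically on $g$ and $L$. The threshold for $L$ is uniform in $I$, and in $g$ on compact subintervals of $(0,a+b)$. We define
\begin{equation}\label{eq:uhat}
\hat u_j(I)=\delta_j(I)-\frac a{2\pi}\tau_j(\delta(I)).
\end{equation}
Then $\hat u(I)\in U_I$ and $\cW_r(\delta(I))=e_r(e^{-2\pi\hat u_1(I)/a},\ldots,e^{-2\pi\hat u_n(I)/a})$.

\subsection{An entire solution of the Baxter equation}

Fix a compact subinterval of $(b,a+b)$ of positive length. Let $\cG$ be the set of $g$ in it for which the assumption of Lemma \ref{lem:convA} holds both for \eqref{eq:spec} and for its dual. We take $c_0$ so small that $\cG$ has positive measure.

\begin{prop}\label{prop:glue}
For large $L$, all $g\in\cG$ and all $I\in\cI$, the vector $\hat u(I)$ is a Baxter vector.
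\end{prop}
\begin{proof}
Write $\delta=\delta(I)$, $u=\hat u(I)$, $z=q_3e^{-2\pi v/a}$ and $z^\vee=q_3^\vee e^{-2\pi v/b}$. The conditions $|\Re(v-\delta_j)|\ge1/(16\ell)$ for all $j$ define $n+1$ vertical strips, two of which are half-planes. On these strips we put
\[
\cF(v)=F_\delta(v)\,A(z)\,A^\vee(z^\vee),\qquad F(v)=\sum_{N\in\bZ}\cF(v+\ii Ng).
\]
By Lemma \ref{lem:convA}, the series $A$ and $A^\vee$ converge and are bounded there. By \eqref{eq:kappa} and \eqref{eq:kappaas},
\[
|\cF(v)|\le C\exp\Big(\frac{\pi\ell}g(x^2-y^2)-\frac{\pi ng^*}{ab}|x|+C|y|\Big),
\]
with $C$ depending on $L$ and $I$. So $F$ is holomorphic and $\ii g$-periodic on each strip, and it satisfies \eqref{eq:growth}. It is not zero: for $y=g/2$ and $x\to-\infty$, the ratio $|\cF(v+\ii Ng)/\cF(v)|$ tends to $e^{-\pi\ell gN^2}$, so the term $N=0$ dominates.

\smallskip\noindent{\sl Step 1: the Baxter equation.} The first relation in \eqref{eq:kappa} can be written as
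\begin{equation}\label{eq:krho}
\kappa_\delta(v+\ii mb)=\omega^m\rho_m(z)\,\kappa_\delta(v),\qquad\omega=(-1)^ne^{-\pi\ii n\gamma/a}.
\end{equation}
The function $T_u(v)$ is a multiple of $e^{-\pi nv/a}\,\cW(z/q_3)$, and $A^\vee(z^\vee)$ is $\ii b$-periodic in $v$. The Gaussian factors of $e^{\alpha(v-\ii N\gamma)^2}F_\delta(v+\ii Nb)$ depend on $N$ only through $\fq^{\binom N2}$. Therefore \eqref{eq:Aeq} is equivalent to
\[
\sum_{N\in\bZ}\varsigma^Ne^{\alpha(v-\ii N\gamma)^2}\,T_u(v-\ii N\gamma)\,\cF(v+\ii Nb)=0 .
\]
Replace $v$ by $v+\ii l\gamma$, multiply by $\varsigma^l$, and sum over $l\in\bZ$. The double sum converges absolutely. With $m=l-N$ and $b+\gamma=g$, it becomes \eqref{eq:baxter}. So $F$ solves \eqref{eq:baxter} on each strip.

\smallskip\noindent{\sl Step 2: the residues.} It remains to show that the $n+1$ pieces of $F$ are restrictions of one entire function. On each strip, the Fourier coefficients of $F$ are the vertical integrals of $\cF(v)e^{2\pi lv/g}$, $l\in\bZ$. It suffices to show that these integrals are the same on both sides of each line $x=\Re\delta_j$.

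We expand $\cF=\sum_{k,k'}\fq^k(\fq^\vee)^{k'}F_\delta A_kA^\vee_{k'}$ and integrate term by term. Each term is meromorphic in $v$. Its poles between the two strips are among the distinct points
\[
v^-_{m,m'}=\delta_j+\ii mb+\ii m'a,\qquad v^+_{m,m'}=v^-_{m,m'}+\ii g\qquad(m,m'\in\bZ).
\]
The residue theorem applies to each term. Indeed, on horizontal segments at suitable heights $y\to\pm\infty$, \eqref{eq:kappa} bounds $\kappa_\delta A_kA^\vee_{k'}$ by $e^{C|y|\log|y|}$, and the Gaussian factor decays faster.

By \eqref{eq:krho}, its dual, and Proposition \ref{prop:A}\,(3), the poles are at most simple. The residue of $F_\delta A_kA^\vee_{k'}$ at $v^\pm=v^\pm_{m,m'}$ is the coefficient of $\fq^k(\fq^\vee)^{k'}$, taken in the last two factors, of
\begin{equation}\label{eq:res}
r^\pm_{m,m'}=e^{\pi\ell v^\pm(v^\pm-\ii g)/g}\ \omega^m(\omega^\vee)^{m'}\Big(\Res_{v=v^\pm_{0,0}}\kappa_\delta\Big)\,A^\pm_{j,m}\,A^{\vee\pm}_{j,m'} .
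\end{equation}
By \eqref{eq:Apm}, this coefficient vanishes unless $\pm m\ge-k$ and $\pm m'\ge-k'$. In that case
\[
|m|b+|m'|a\le|mb+m'a|+2(kb+k'a).
\]
The first factor of \eqref{eq:res} is Gaussian in $mb+m'a$. Together with Lemma \ref{lem:convA}, this shows that the contribution of $(k,k',m,m')$ is at most
\[
C_{L,I}\,(\ell^C\fq)^k(\ell^C\fq^\vee)^{k'}\,2^{-|m|-|m'|}.
\]
So the fourfold sum converges absolutely for large $L$. The factor $e^{2\pi lv/g}$ has constant modulus on the line of poles, and takes the same value at $v^+_{m,m'}$ and $v^-_{m,m'}$. It is therefore enough to prove that $r^+_{m,m'}+r^-_{m,m'}=0$.

\smallskip\noindent{\sl Step 3: the cancellation.} The ratio of the first factors in $r^+_{m,m'}$ and $r^-_{m,m'}$ is
\[
e^{2\pi\ii\ell v^-_{m,m'}}=e^{2\pi\ii\ell\delta_j}\,\fq^m(\fq^\vee)^{m'}.
\]
By \eqref{eq:kappa}, the ratio of the two residues of $\kappa_\delta$ is $(-1)^n\exp(2\pi\ii\sum_k\vartheta(\delta_j-\delta_k))$. Using \eqref{eq:Apm} and its dual, we obtain, for all $m$ and $m'$,
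\[
r^+_{m,m'}=(-1)^n\exp\big(2\pi\ii Z_j(\delta)-w_j-w_j^\vee\big)\,r^-_{m,m'} .
\]
By \eqref{eq:EQC}, the factor on the right is $(-1)^ne^{2\pi\ii I_j}=-1$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:allL}}

Let $g\in\cG$ and let $L$ be large. By Propositions \ref{prop:label} and \ref{prop:glue}, $\hat u(I)=u(I)$ for all $I$. So the joint spectrum is given by \eqref{eq:EI}.

We pass to an arbitrary $g\in(0,a+b)$ by analytic continuation. Take a compact interval in $(0,a+b)$ containing $\cG$ and the given value, and fix a large $L$. On this interval the functions $\cW_r(\delta(I))$ are real analytic in $g$. By Proposition \ref{prop:hilbert}, so are the countably many branches of joint eigenvalues. A given branch and a given $(\cW_r(\delta(I)))_r$ agree either identically or at finitely many points. Since $\cG$ is uncountable, it contains a point at which every coincidence is an identical one. The bijection between branches and $\cI$ at that point therefore holds on the whole interval.

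The vectors $\hat u(I)$ lie in the disjoint polydiscs $U_I$. Their components have decreasing real parts and small imaginary parts. Hence the joint eigenvalues \eqref{eq:EI} are distinct, which proves Theorem \ref{thm:main}\,(3).

Since the $E_r(I)$ are real and the numbers $e^{-2\pi\hat u_j(I)/a}$ have distinct moduli, $\hat u(I)$ is real. The map $\delta\mapsto\hat u$ in \eqref{eq:uhat} is injective on $U_I$, and commutes with complex conjugation by Lemma \ref{lem:convW}. So $\delta(I)$ is real, and lies in $\cU$. Any solution of \eqref{eq:EQC} in $\cU$ satisfies $|Z(\delta)-I|\le e^{-cL}$, so it lies in $U_I$ and equals $\delta(I)$. This proves Theorem \ref{thm:main}\,(2).

Finally, apply Proposition \ref{prop:hilbert} to the path \eqref{eq:pqt} with $0<L<\infty$. The same countability argument identifies its branches, for $L\ge L_0$, with the functions \eqref{eq:EI}. This proves Theorem \ref{thm:allL}.\qed

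\section{Concluding remarks}

The dual series $w_j^\vee$ has a simple origin in our proof. The Baxter equation only involves shifts of $\cF$ by $\ii b$, so it leaves an $\ii b$-periodic factor undetermined. The poles of $F_\delta$ lie along both periods $\ii a$ and $\ii b$, and it is the factor $A^\vee$ which makes all of them cancel at once.

Our results have two limitations. First, Theorem \ref{thm:main} assumes that $b/a$ is Diophantine. For rational $b/a$ the series $w_j$ and $w_j^\vee$ are in general undefined separately, and their poles are expected to cancel in the sum \cite{HSZ}. We have not proved the convergence of the combined series in that case. The spectrum there is nevertheless a limit of the spectra in Theorem \ref{thm:allL}, by Proposition \ref{prop:hilbert}, and Proposition \ref{prop:label} needs no arithmetic condition. Second, we prove convergence only for $L\ge L_0$, with $L_0$ depending on $n$. Shorter circles are reached by analytic continuation.

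We expect that the branch $\vep^{(r)}_\lambda(p)$ carries the quantum numbers $I_j=\lambda_j+\frac{n+1}2-j$, but we have only shown that some bijection between the two labelings exists. It would also be desirable to express the eigenfunctions themselves, on a long circle, through the asymptotically free eigenfunctions of \cite{LNS} at the two sets of parameters \eqref{eq:spec}, and to treat the van Diejen systems by the same method.

\end{document}
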